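\documentclass{article}
\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\an}{\mathrm{an}}

\newtheorem{prop}{Proposition}
\newtheorem{theo}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}

\title{Existence of invariant norms in equal characteristic.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

We prove the equal characteristic analogue of the conjecture of Schneider,
Teitelbaum and Breuil on invariant norms for locally algebraic spherical
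Hecke modules (\cite{ST}, \cite{BS}). The result holds for every split
reductive group, every algebraic weight and every $p$, and the completions
that we obtain are admissible.

We first recall the problem.

Let $F$ be a local field of residue characteristic $p$, let $G$ be a split
reductive group, and let $K\subset G(F)$ be hyperspecial. Take coefficients
in a valued extension $E$ of $F$. A character $\chi$ of the spherical Hecke
algebra defines a smooth representation $\pi(\chi)$, the largest quotient of
$\mathrm{ind}_K^{G(F)}1$ on which this algebra acts by $\chi$. Let $V$ be an
irreducible algebraic representation. If $\pi(\chi)\otimes V$ carries a
non-zero invariant seminorm, then $\chi$ satisfies an inequality of Mazur
type: its Newton polygon lies above a Hodge polygon given by the highest
weight of $V$ (\cite{ST}, \cite{Em}, \cite{Hu}). For $F$ finite over $\Qp$,
the conjecture asserts the converse. One also expects a completion which is an
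admissible Banach representation.

For $F$ finite over $\Qp$, the converse is known for $\GL_2(\Qp)$ by the work
of Berger and Breuil (\cite{BB}), and for $\GL_2(F)$ under restrictions on the
weights or the slopes (\cite{Vi}, \cite{DI}, \cite{AKS}, \cite{As}). Patching
gives further cases for $\GL_n$ (\cite{CEG}, \cite{Py}). Gro\ss e-Kl\"onne
treats split groups over $\Qp$ with connected centre and weights in the bottom
alcove, by proving that the universal module is free over the Hecke algebra
(\cite{GK}). Sorensen obtains norms on discrete series twisted by $V$, by
embedding them in spaces of automorphic forms (\cite{So}).

The same question arises for $F=\mathbb{F}_q((t))$. The field $E$ then has
characteristic $p$, and one may replace the trivial representation of $K$ by
any irreducible smooth representation $\sigma$; we write $\pi(\sigma,\chi)$.
The Hecke algebra is the algebra of the monoid of dominant coweights, and, if
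$\xi$ is the highest weight of $V$, the inequality reads
$$ |\xi(\lambda(t))\,\chi(\lambda)|\leq 1\quad
\mbox{for every dominant coweight }\lambda. \leqno(*)$$
For $\GL_n$, let $\chi_i$ be the value of $\chi$ on the $i$-th fundamental
coweight. Then $(*)$ says that the Newton polygon of
$1+\chi_1X+\dots+\chi_nX^n$ lies above the polygon with slopes
$-\xi_1,\dots,-\xi_n$, and that the two have the same end points.

When $V$ is trivial, the converse follows from freeness in the cases where
freeness is known, such as $\GL_2$, or semisimple rank two with connected
centre and $\sigma$ trivial (\cite{BL}, \cite{GK}). For the Steinberg
representation of $\GL_2$ twisted by a symmetric power, an invariant norm is
provided by the measures that Teitelbaum attaches to Drinfeld cusp forms
(\cite{Te}). We know of no earlier result for principal series and arbitrary
weights, even for $\GL_2$.

We prove that $(*)$ holds if and only if $\pi(\sigma,\chi)\otimes V$ has a
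non-zero invariant seminorm, and if and only if it has a non-zero map to an
admissible unitary Banach representation (th.~\ref{main}). For irreducible
principal series, this decides exactly when there is an invariant norm
(cor.~\ref{ps}). We also prove the existence of a non-zero admissible unitary
completion for locally analytic principal series satisfying Emerton's
condition (th.~\ref{analytic}). We prove nothing about finite extensions of
$\Qp$: the argument uses the discrete subring $\mathbb{F}_q[t^{-1}]$ of $F$.

Here is an outline of the proofs.

We need a non-zero linear form on $\pi(\sigma,\chi)\otimes V$ which is bounded
on every orbit. It comes from an Eisenstein series for a congruence subgroup of
$G(\mathbb{F}_q[t^{-1}])$, viewed as a formal series in the Satake parameter.
The coefficients of this series are bounded, but its terms grow in the region
$(*)$. We multiply it by one zeta function for each simple root. Each
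coefficient then becomes a combination of sums of a polynomial function over
finite affine spaces, whose dimension grows with the distance from the exponent
to the dominant cone (prop.~\ref{rankone}). In characteristic $p$ these sums
vanish as soon as the dimension exceeds the degree. So, up to a fixed shift,
the series is a polynomial with dominant exponents (prop.~\ref{support}), and
it is bounded on the whole region $(*)$. Its first non-zero Taylor coefficient
at $\chi$ is the required form. Admissibility comes from the Hecke operators at
the place $t=\infty$ (prop.~\ref{eigen} and \ref{adm}).

Eisenstein series over function fields, and their study by means of the
parabolic subgroups of semisimple rank one, are classical with complex
coefficients (\cite{Ha}). The vanishing of sums over affine spaces is the
argument by which Goss proves that his zeta function is a polynomial at
negative integers (chap.~8 of \cite{Go}). The use of automorphic forms as a
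source of invariant norms is as in \cite{Te} and \cite{So}.

We now fix the notation, allowing slightly more general weights. Let
$k=\mathbb{F}_q$, $F=k((t))$ and $\cO=k[[t]]$. Let $G$ be a split connected
reductive group over $k$, with a split maximal torus $T$ and a set of positive
roots, and let $K=G(\cO)$. We denote by $B=TU$ the Borel subgroup of the
\emph{negative} roots, and by $U^+$ the unipotent group opposite to $U$. Let
$\Lambda=X_*(T)$, let $\Lambda^+$ be the monoid of dominant coweights, and put
$t^\nu=\nu(t)$. We write $\mu\leq\lambda$ if $\lambda-\mu$ is a non-negative
combination of positive coroots. Let $2\rho$ and $2\rho^\vee$ be the sums of
the positive roots and of the positive coroots. We put
$$ l(\nu)=\langle 2\rho,\nu\rangle,\qquad
d(\nu)=\max\big(\{0\}\cup\{-\langle\alpha,\nu\rangle\ ;\ \alpha
\mbox{ simple}\}\big).$$
Thus $\nu+2n\rho^\vee$ is dominant for every integer $n\geq d(\nu)$.

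Let $E$ be a complete discretely valued field containing $k$, with ring of
integers $\cO_E$ and residue field $k_E$. For a dominant weight $\eta$, let
$L(\eta)$ be the irreducible representation of $G$ over $k$ with highest weight
$\eta$. We fix continuous embeddings $\iota_1,\dots,\iota_m:F\rightarrow E$ and
dominant weights $\xi_1,\dots,\xi_m$, and we put
$$V=\bigotimes_i\, \big(L(\xi_i)\otimes_{k,\iota_i}E\big),\qquad
\xi=\prod_i\iota_i\circ\xi_i:T(F)\rightarrow E^\times,$$
the group $G(F)$ acting on the $i$-th factor through $\iota_i$ (above, $m=1$).
We fix an absolutely irreducible representation $\sigma_0$ of $G(k)$ over $k$,
and view $\sigma=\sigma_0\otimes_kE$ as a representation of $K$.

All seminorms are ultrametric. A \emph{unitary Banach representation} is an
$E$-Banach space with a continuous isometric action of $G(F)$. It is
\emph{admissible} if the reduction of its unit ball modulo the maximal ideal of
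$\cO_E$ has finite-dimensional invariants under each compact open subgroup.

\section{Hecke algebras and the necessity of the inequality.}

\subsection{Reminders (\cite{He1}, \cite{He2}, \cite{HV1}).}\label{satake}

Let $X=E[G(F)]\otimes_{E[K]}\sigma$ be the compact induction of $\sigma$. We
write $[g,s]$ for $g\otimes s$, and $\cH$ for $\mathrm{End}_{G(F)}(X)$. The
space of $U(k)$-invariant linear forms on $\sigma$ is a line. Let $\pr_\sigma$
be a generator defined over $k$, and let $\psi$ be the character of $T(\cO)$
such that $\pr_\sigma(hs)=\psi(h)\pr_\sigma(s)$. Let $(z^\nu)$ be the standard
basis of $E[\Lambda]$. By the Iwasawa decomposition, there is a linear map
$e:X\rightarrow E[\Lambda]$ such that
$$e([ut^\nu\kappa,s])=\pr_\sigma(\kappa s)\,z^\nu,\qquad
u\in U(F),\ \kappa\in K.$$

The Satake isomorphism in characteristic $p$ is due to Herzig, and to Henniart
and Vign\'eras for arbitrary local fields. It says the following:

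- for $\tau\in\cH$ one has $e\circ\tau=S(\tau)\,e$ with $S(\tau)\in E[\Lambda]$,
and $S$ is an isomorphism of $\cH$ onto $E[\Lambda^+]$, defined over $k$;

- for $\lambda\in\Lambda^+$, the operator $\tau_\lambda=S^{-1}(z^\lambda)$ sends
$[1,s]$ to a sum of elements $[g,s']$ with $g\in Kt^\mu K$, $\mu\in\Lambda^+$
and $\mu\leq\lambda$.

A character $\chi:\cH\rightarrow E$ is thus a homomorphism
$\lambda\mapsto\chi(\lambda)=\chi(\tau_\lambda)$ from $\Lambda^+$ to the
multiplicative monoid $E$. We put $\pi(\sigma,\chi)=X\otimes_{\cH,\chi}E$.

We shall also use the following fact, valid over any local field with
uniformizer $t$ (4.4.4 of \cite{BT}). Let $\lambda\in\Lambda^+$. If
$Kt^\lambda K\cap U(F)t^\nu K$ is non-empty, then $\nu\leq\lambda$, and for
$\nu=\lambda$ this set is the single coset $t^\lambda K$.

\subsection{}\label{Y}

Put $Y=X\otimes V$ and $W=[1,\sigma]\otimes V$, so that $Y$ is the direct sum
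of the $gW$ for $g\in G(F)/K$. The $k$-structures of $\sigma$ and of the factors
of $V$ define a $K$-invariant norm on $W$. We extend it to the $G(F)$-invariant
norm on $Y$ for which the direct sum is orthogonal. The orbit maps are
continuous for this norm.

We normalize the basis of $E[\Lambda]$ by putting
$$x^\nu=\xi(t^\nu)z^\nu ,$$
and we let $E[\Lambda^+]$ act on $Y$ through $S^{-1}$. Then $x^\lambda$ acts on
$\pi(\sigma,\chi)\otimes V$ by the scalar
$a(\lambda)=\xi(t^\lambda)\chi(\lambda)$. Condition $(*)$ says that $a$ takes its
values in $\cO_E$.

\begin{prop}\label{nec}
If $\pi(\sigma,\chi)\otimes V$ has a non-zero invariant seminorm, then $(*)$
holds.
\end{prop}

\emph{Proof.} Let $\lambda\in\Lambda^+$, $s\in\sigma_0$ and $v\in V$. Write
$\tau_\lambda[1,s]=\sum_j[g_j,s_j]$ with $s_j\in\sigma_0$ and
$g_j\in Kt^{\mu_j}K$, where $\mu_j\leq\lambda$ is dominant. We have
$$x^\lambda([1,s]\otimes v)=\xi(t^\lambda)\sum_j
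g_j\big([1,s_j]\otimes g_j^{-1}v\big).$$
The norm of $g_j^{-1}$ on $V$ is $|\xi(t^{\mu_j})|^{-1}\leq|\xi(t^\lambda)|^{-1}$.
So $x^\lambda$ has norm at most $1$ on $Y$.

Pull the given seminorm back to a seminorm $\|\ \|'$ on $Y$. Since it is
invariant and $W$ has finite dimension, we have $\|\ \|'\leq C\|\ \|$ for some
$C$. Hence $|a(\lambda)|^n\|y\|'=\|x^{n\lambda}y\|'\leq C\|y\|$ for all $n\geq0$
and $y\in Y$. Taking $\|y\|'\neq0$ gives $|a(\lambda)|\leq1$.

\section{Eisenstein series with coefficients of characteristic $p$.}

\subsection{The universal principal series.}\label{univ}

Let $\omega:T(\cO)\rightarrow\cO_E^\times$ be a continuous character. Let $\cW$
be the space of continuous functions $w:K\rightarrow E$ such that
$w(uh\kappa)=\omega(h)w(\kappa)$ for $u\in U(\cO)$ and $h\in T(\cO)$. For
$w\in\cW$, define $\phi_w:G(F)\rightarrow E[\Lambda]$ by
$$\phi_w(ut^\nu\kappa)=w(\kappa)\,x^\nu,\qquad u\in U(F),\ \kappa\in K.$$
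For $g\in U(F)t^\nu K$ we write $H(g)=\nu$. The $\phi_w$ generate an
$E[\Lambda]$-module $\cI\simeq\cW\otimes E[\Lambda]$. As $H$ takes finitely many
values on a compact set, $G(F)$ acts on $\cI$ by right translations. Every
$\phi\in\cI$ satisfies $\phi(ut^\nu g)=x^\nu\phi(g)$.

We shall use this in two cases.

\emph{The algebraic case.} Here $\omega=\psi\xi|_{T(\cO)}$. Let
$\pr_V:V\rightarrow E$ be the coordinate on the highest weight line, normalized
to have norm $1$. It is invariant under $U(F)$. The formula
$j(y)(g)=(e\otimes\pr_V)(gy)$ defines a map
$$j:Y\rightarrow\cI$$
which is $G(F)$-equivariant and $E[\Lambda^+]$-linear. It sends
$[1,s]\otimes v$ to $\phi_w$, where
$w(\kappa)=\pr_\sigma(\kappa s)\pr_V(\kappa v)$. We denote by
$\cW_{\mathrm{alg}}$ the span of these functions $w$. It is stable under $K$.

\emph{The analytic case.} Here $E$ is a valued extension of $F$ and $\omega$ is
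locally analytic. For $s\geq1$, each coset in $K$ of the kernel of
$K\rightarrow G(\cO/t^s)$ is the set of $F$-points of a closed polydisc. Let
$\cW_s$ be the space of those $w\in\cW$ which are rigid analytic on these
polydiscs, and let $\|w\|_s$ be the maximum of the Gauss norms. This is a Banach
space on which $K$ acts continuously by isometries.

\subsection{Definition of the series.}\label{def}

Put $\theta=t^{-1}-1$ and $A=k[t^{-1}]=k[\theta]$. The ring $A$ is discrete in
$F$, and $F=\theta A\oplus\cO$. Let $\Gamma$ be the kernel of
$G(A)\rightarrow G(A/\theta)=G(k)$, and put $\Gamma_U=\Gamma\cap U(F)$. Since
$T(A)=T(k)$, we have $\Gamma\cap B(F)=\Gamma_U$.

For a non-zero element $r$ of $F$ or of $F^2$, let $\deg r$ be the least integer
$i$ such that $t^ir$ is integral. On $A$ this is the usual degree.

Let $\cN$ be the ring of formal series $\sum c_\nu x^\nu$ which have, for each
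$C$, only finitely many non-zero terms with $l(\nu)\geq -C$. For a simple root
$\alpha$, put
$$\zeta_\alpha=\sum_{c\in1+\theta A}
\omega\big(\alpha^\vee(t^{\deg c}c)\big)\,x^{-(\deg c)\alpha^\vee}\in\cN,$$
and let $\zeta$ be the product of the $\zeta_\alpha$. The coefficients of $\zeta$
lie in $\cO_E$, and $\zeta-1$ involves only exponents with $l(\nu)<0$. For
$\phi\in\cI$, put
$$\cE(\phi)=\zeta\cdot\sum_{\gamma\in\Gamma_U\backslash\Gamma}\phi(\gamma).$$

\begin{prop}\label{conv}
This formula defines a $\Gamma$-invariant and $E[\Lambda]$-linear map
$\cE:\cI\rightarrow\cN$. For $w\in\cW$ and $g\in G(F)$, the coefficients of
$\cE(g\phi_w)$ are bounded by $\sup_K|w|$. The coefficient of $x^0$ in
$\cE(\phi_w)$ is $w(1)$.
\end{prop}

\emph{Proof.} Let $L=L(2\rho)$, and let $\pr\in L^*$ be the coordinate on the
highest weight line. As $2\rho$ is regular, the stabilizer in $G(F)$ of the line
spanned by $\pr$ is $B(F)$. So $\gamma\mapsto\pr\circ\gamma$ embeds
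$\Gamma_U\backslash\Gamma$ in $L^*\otimes_kA$, which is discrete in
$L^*\otimes_kF$. For the standard norm on this space we have
$\|\pr\circ g\|=|t|^{l(H(g))}$.

It follows that, for given $g$ and $C$, only finitely many classes $\gamma$
satisfy $l(H(\gamma g))\geq-C$. Each coefficient of
$\sum_\gamma\phi_w(\gamma g)$ is therefore a finite sum of values of $w$. This
gives the first two assertions.

A non-zero element of $L^*\otimes A$ has norm at least $1$, with equality only if
it is constant. If $\pr\circ\gamma$ is constant, it equals its reduction modulo
$\theta$, which is $\pr$. Hence $l(H(\gamma))<0$ for $\gamma\notin\Gamma_U$, and
the last assertion follows.

\subsection{Reduction to rank one.}

Let $\alpha$ be a simple root and let $\varphi:\SL_2\rightarrow G$ be the
corresponding homomorphism. It sends $\mathrm{diag}(c,c^{-1})$ to
$\alpha^\vee(c)$, and the lower unipotent matrices into $U$. For $w\in\cW$ and
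$\kappa\in K$, define $f_{w,\kappa}:\cO^2\rightarrow E$ as follows:

- if $r$ is the first row of $m_0\in\SL_2(\cO)$, then
$f_{w,\kappa}(r)=w(\varphi(m_0)\kappa)$, which does not depend on the choice of
$m_0$;

- if $r\in t\cO^2$, then $f_{w,\kappa}(r)=0$.

For $c\in\cO^\times$ we have
$f_{w,\kappa}(cr)=\omega(\alpha^\vee(c))f_{w,\kappa}(r)$.

\begin{prop}\label{rankone}
Let $w\in\cW$, $g\in G(F)$ and $\mu\in\Lambda$. The coefficient of $x^\mu$ in
$\cE(g\phi_w)$ is a finite $\cO_E$-linear combination of sums
$$\sum_{r\in r_0+Z}f_{w,\kappa}(r),$$
where $\kappa\in K$, $r_0\in\cO^2$, and $Z$ is a finite $k$-subspace of $\cO^2$
with $\dim_kZ\geq-\langle\alpha,\mu\rangle$.
\end{prop}

\emph{Proof.} This coefficient is a finite $\cO_E$-linear combination of
coefficients of $\zeta_\alpha\sum_\gamma\phi_w(\gamma g)$, taken at exponents
$\mu'=\mu+\sum_{\beta\neq\alpha}i_\beta\beta^\vee$ with $\beta$ simple and
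$i_\beta\geq0$. These exponents satisfy
$\langle\alpha,\mu'\rangle\leq\langle\alpha,\mu\rangle$. So we may replace
$\zeta$ by $\zeta_\alpha$.

Let $P\supset B$ be the parabolic subgroup of semisimple rank one attached to
$\alpha$, and put $\Gamma_P=\Gamma\cap P(F)$. Group the terms according to their
classes in $\Gamma_P\backslash\Gamma$. Only finitely many classes contribute to a
given coefficient. As $g$ is arbitrary, it is enough to prove the statement for
$$\Sigma=\zeta_\alpha\sum_{\gamma\in\Gamma_U\backslash\Gamma_P}\phi_w(\gamma g).$$

Let $\Omega=(1,0)+\theta A^2$, and let $\Omega_0\subset\Omega$ be the set of
coprime pairs.

\begin{lemma}\label{reps}
Each $r\in\Omega_0$ is the first row of a matrix $m_r\in\SL_2(A)$ congruent to
$1$ modulo $\theta$. The $\varphi(m_r)$ form a system of representatives of
$\Gamma_U\backslash\Gamma_P$. Multiplication is a bijection
$(1+\theta A)\times\Omega_0\rightarrow\Omega$.
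\end{lemma}

\emph{Proof.} Complete $r$ to a matrix of $\SL_2(A)$. Subtracting a constant
multiple of $r$ from the second row makes it congruent to $1$.

By means of $\varphi$ and the first row, $B\backslash P$ is identified with
$\mathbb{P}^1$. As $\Gamma\cap B(F)=\Gamma_U$, the set
$\Gamma_U\backslash\Gamma_P$ embeds in the set of points of $\mathbb{P}^1(A)$
which reduce to $(1:0)$ modulo $\theta$. Each such point has a unique
representative $r\in\Omega_0$, and it is the image of $\varphi(m_r)$.

Finally, the ideal generated by the entries of an element of $\Omega$ is prime to
$\theta$, so it has a unique generator in $1+\theta A$. This proves the lemma.

We return to the proposition. Write $g=u\,\varphi(u_0)\,t^\nu\kappa$, with $u$ in
the unipotent radical of $P(F)$, $u_0\in\SL_2(F)$ lower unipotent, and
$\kappa\in K$. Put
$$n=\langle\alpha,\nu\rangle,\qquad D=\mathrm{diag}(t^n,1),\qquad
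M=t^{-n}u_0D,$$
so that $\det M=t^{-n}$. We have
$$\varphi(m_r)\,g\in U(F)\,t^\nu\,\varphi(D^{-1}m_ru_0D)\,\kappa,$$
and the first row of $D^{-1}m_ru_0D$ is $rM$. Let $i=\deg(rM)$, and let
$m_0\in\SL_2(\cO)$ have first row $t^irM$. Then $\varphi(D^{-1}m_ru_0D)$ lies in
$U(F)\,t^{-i\alpha^\vee}\varphi(m_0)$. Hence
$\phi_w(\varphi(m_r)g)=x^\nu\,\Phi(rM)$, where
$$\Phi(r')=f_{w,\kappa}(t^{\deg r'}r')\,x^{-(\deg r')\alpha^\vee}
\qquad\mbox{for } r'\in F^2,\ r'\neq0.$$
For $c\in F^\times$ we have
$\Phi(cr')=\omega(\alpha^\vee(t^{\deg c}c))\,x^{-(\deg c)\alpha^\vee}\Phi(r')$.
Lemma~\ref{reps} therefore gives $\Sigma=x^\nu\sum_{r\in\Omega}\Phi(rM)$. Since
$f_{w,\kappa}$ vanishes on $t\cO^2$, this is
$$\Sigma=\sum_{i\in\Z}x^{\nu-i\alpha^\vee}
\sum_{r'\in\,t^i\Omega M\,\cap\,\cO^2}f_{w,\kappa}(r').$$

The set $t^i\Omega M\cap\cO^2$ is either empty or a coset of
$Z=t^i\theta A^2M\cap\cO^2$. The space $Z$ is isomorphic to $\theta A^2\cap\cL$,
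where $\cL$ is the lattice $t^{-i}\cO^2M^{-1}$. This intersection is the kernel
of the projection $\cL\rightarrow\cO^2$ along $\theta A^2$. The projection is the
identity on $\cL'=\cL\cap\cO^2$, so its kernel is isomorphic to that of
$\cL/\cL'\rightarrow\cO^2/\cL'$. Thus $Z$ is finite and
$$\dim_kZ\geq\dim_k\cL/\cL'-\dim_k\cO^2/\cL'=2i-n
=-\langle\alpha,\nu-i\alpha^\vee\rangle .$$
This completes the proof of the proposition.

\subsection{The coefficients outside the dominant cone.}

\begin{prop}\label{support}
Let $g\in G(F)$ and $w\in\cW$, and write $\cE(g\phi_w)=\sum_\mu c_\mu x^\mu$.

1) In the algebraic case, there is an integer $N\geq0$, depending only on $q$ and
$V$, such that $c_\mu=0$ whenever $w\in\cW_{\mathrm{alg}}$ and $d(\mu)>N$.

2) In the analytic case, let $s\geq1$ and $0<\epsilon<1$. There is a constant
$C$, independent of $g$, $w$ and $\mu$, such that
$|c_\mu|\leq C\epsilon^{d(\mu)}\|w\|_s$ for $w\in\cW_s$.
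\end{prop}

\emph{Proof.} If $d(\mu)=0$, both assertions follow from
proposition~\ref{conv}. Otherwise choose a simple root $\alpha$ with
$\langle\alpha,\mu\rangle=-d(\mu)$. By proposition~\ref{rankone}, we have to
estimate the sum of $f=f_{w,\kappa}$ over a coset of a subspace $Z$ of dimension
at least $d(\mu)$.

\begin{lemma}\label{carlitz}
Let $Z$ be a finite $\Fp$-vector space, and let $h_1,\dots,h_n:Z\rightarrow E$ be
affine maps, with $n<\dim_{\Fp}Z$. Then $\sum_{r\in Z}h_1(r)\cdots h_n(r)=0$.
\end{lemma}

\emph{Proof.} In coordinates on $Z$, each monomial of the product omits a
variable. Summing over this variable multiplies it by $p$.

We prove 1). Take $N=2(q-1)+\sum_i\langle\xi_i,2\rho^\vee\rangle$. By linearity,
and since $\cW_{\mathrm{alg}}$ is stable under $K$, we may suppose that
$$f(r)=\pr_\sigma(\varphi(m_0)s)\,\pr_V(\varphi(m_0)v)$$
for $r\notin t\cO^2$, with $v$ a pure tensor.

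The first factor, extended by zero, is a function of the reduction of $r$ in
$k^2$. It is therefore a polynomial of degree at most $2(q-1)$ in the two
coordinates of this reduction.

A regular function on $\SL_2$ which is left invariant under the lower unipotent
group is a polynomial in the first row. So the second factor is a product, over
$i$, of homogeneous polynomials of degree $\langle\xi_i,\alpha^\vee\rangle$ in
the two coordinates of $\iota_i(r)$.

Thus $f$ is, on the whole of $\cO^2$, a linear combination of products of at most
$N$ additive maps $\cO^2\rightarrow E$. By lemma~\ref{carlitz}, its sum over a
coset of $Z$ vanishes if $d(\mu)>N$.

We prove 2). We may suppose $\|w\|_s\leq1$. On a coset of $t^s\cO^2$ which is not
contained in $t\cO^2$, we can take for $m_0$ one of the matrices
$$\begin{pmatrix}r_1&r_2\\0&r_1^{-1}\end{pmatrix},\qquad
\begin{pmatrix}r_1&r_2\\-r_2^{-1}&0\end{pmatrix}.$$
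So $f$ is rigid analytic on each coset of $t^s\cO^2$, with Gauss norm at most
$1$. Choose $i\geq s$ with $|t|^{i-s}\leq\epsilon$, and take $C=\epsilon^{-2i}$.
The estimate is clear if $d(\mu)\leq2i$.

Otherwise, the space $Z'=Z\cap t^i\cO^2$ has dimension at least
$n=d(\mu)-2i>0$. On each coset of $Z'$, expand $f$ in a Taylor series about a
point of the coset. The terms of degree less than $n$ have sum zero by
lemma~\ref{carlitz}. The other terms are bounded by
$|t|^{(i-s)n}\leq C\epsilon^{d(\mu)}$. This completes the proof of the
proposition.

\section{Hecke operators at the place $t=\infty$.}

\subsection{}\label{infty}

Put $F_\infty=k((t^{-1}))$ and $K_\infty=G(k[[t^{-1}]])$. Let $\Gamma'$ be the
kernel of the map $G(k[t,t^{-1}])\rightarrow G(k)$ given by $t\mapsto1$. It is a
subgroup of both $G(F)$ and $G(F_\infty)$. It contains the $t^\nu$, and
$\Gamma'\cap K_\infty=\Gamma$.

The group $\Gamma'_B=\Gamma'\cap B(F)$ is the union of the sets
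$t^\nu(\Gamma'\cap U(F))$. The group $\Gamma'\cap U(F)$ is dense in
$U(F_\infty)$, because $\theta\,k[t,t^{-1}]$ is dense in $F_\infty$. The Iwasawa
decomposition therefore gives $G(F_\infty)=K_\infty\Gamma'_B$, whence
$\Gamma'=\Gamma\,\Gamma'_B=\Gamma'_B\,\Gamma$.

For $\lambda\in\Lambda^+$, put
$\Gamma'_\lambda=\Gamma'\cap K_\infty t^\lambda K_\infty$. We obtain bijections
of finite sets
$$\Gamma_U\backslash(\Gamma'_B\cap\Gamma'_\lambda)\simeq
\Gamma\backslash\Gamma'_\lambda\simeq
K_\infty\backslash K_\infty t^\lambda K_\infty .$$
For a function $f$ on $\Gamma\backslash G(F)$, put
$$(T^\infty_\lambda f)(g)=
\sum_{\gamma'\in\Gamma\backslash\Gamma'_\lambda}f(\gamma'g).$$
These operators commute with right translations.

\begin{prop}\label{eigen}
For each $\lambda\in\Lambda^+$, there is an $\Fp$-linear combination $s_\lambda$
of the $x^\nu$ with $\nu\in\Lambda^+$ such that, for all $\phi\in\cI$,
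$$\sum_{\gamma'\in\Gamma\backslash\Gamma'_\lambda}\cE(\gamma'\phi)
=s_\lambda\,\cE(\phi).$$
\end{prop}

\emph{Proof.} The left hand side is $\zeta$ times the sum of $\phi$ over
$\Gamma_U\backslash\Gamma'_\lambda$. Fix representatives $\gamma$ of
$\Gamma_U\backslash\Gamma$. Each element of $\Gamma'_\lambda$ is uniquely of the
form $b\gamma$ with $b\in\Gamma'_B\cap\Gamma'_\lambda$. If
$b\in t^{\nu(b)}U(F)$, then $\phi(b\gamma)=x^{\nu(b)}\phi(\gamma)$. So the
formula holds with
$$s_\lambda=\sum_{b\in\Gamma_U\backslash(\Gamma'_B\cap\Gamma'_\lambda)}
x^{\nu(b)}.$$
Let $\varpi=t^{-1}$, a uniformizer of $F_\infty$. Passing to inverses, we see
that the coefficient of $x^\nu$ is the class modulo $p$ of the number of cosets
of $K_\infty$ in
$K_\infty\varpi^\lambda K_\infty\cap U(F_\infty)\varpi^\nu K_\infty$. This is a
coefficient of a Satake transform for $F_\infty$ and the trivial representation
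of $K_\infty$. By \ref{satake}, it vanishes unless $\nu$ is dominant.

\subsection{Admissibility of the eigenspaces.}

Let $a$ be a homomorphism from $\Lambda^+$ to the multiplicative monoid $\cO_E$.
We also write $a$ for the character $x^\nu\mapsto a(\nu)$ of $E[\Lambda^+]$, so
that $a(s_\lambda)\in\cO_E$.

Let $\Pi(a)$ be the space of bounded functions
$f:\Gamma\backslash G(F)\rightarrow E$ such that:

- the right translate $gf$ depends continuously on $g$, for the supremum norm;

- $T^\infty_\lambda f=a(s_\lambda)f$ for all $\lambda\in\Lambda^+$.

With the supremum norm, it is a unitary Banach representation of $G(F)$.

\begin{prop}\label{adm}
The representation $\Pi(a)$ is admissible, and so are its closed
subrepresentations.
\end{prop}

\emph{Proof.} The reduction of the unit ball of any of these representations
embeds in a common eigenspace of the $T^\infty_\lambda$ on the functions
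$\Gamma\backslash G(F)\rightarrow k_E$. It is therefore enough to show that, for
an open subgroup $J$ of $K$, every common eigenspace on the functions
$\Gamma\backslash G(F)/J\rightarrow k_E$ has finite dimension.

By the Birkhoff decomposition, which is the classification of $G$-bundles on the
projective line, $G(F)$ is the union of the sets $G_\nu=G(A)t^\nu K$ for
$\nu\in\Lambda^+$. As $G(A)=\Gamma\,G(k)$, each set $\Gamma\backslash G_\nu/J$ is
finite.

\begin{lemma}\label{leading}
Let $\lambda,\nu,\mu\in\Lambda^+$, and suppose that every root orthogonal to
$\nu$ is orthogonal to $\lambda$. Let $\gamma'\in\Gamma'_\lambda$ be such that
$\gamma't^\nu\in G_\mu$. Then $l(\mu)\leq l(\lambda+\nu)$, and equality implies
$\gamma'\in\Gamma t^\lambda$.
\end{lemma}

\emph{Proof.} Let $L=L(2\rho)$, and let $v_-\in L$ be a lowest weight vector. It
has weight $-2\rho$ and is fixed by $U$. Give $L\otimes_kF_\infty$ the standard
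norm, with $|t|_\infty=q$. For $\lambda'$ dominant, an element of
$K_\infty t^{\lambda'}K_\infty$ multiplies the norm of a vector by at least
$q^{-l(\lambda')}$.

Write $\gamma't^\nu=\gamma t^\mu\kappa$ with $\gamma\in G(A)\subset K_\infty$ and
$\kappa\in K$. Then $\kappa$ lies in $G(k[t,t^{-1}])\cap K=G(k[t])$. The vector
$v=\kappa^{-1}v_-$ is a non-zero element of $L\otimes k[t]$, so $\|v\|\geq1$. We
have
$$q^{-l(\mu)}=\|\gamma't^\nu v\|\geq q^{-l(\lambda)}\|t^\nu v\|
\geq q^{-l(\lambda+\nu)}\|v\|\geq q^{-l(\lambda+\nu)},$$
which is the inequality.

Suppose that equality holds. Then $v$ is constant, so $v=\kappa(0)^{-1}v_-$ lies
in $G(k)v_-$. Moreover $v$ belongs to the subspace $L_\nu$ of $L$ on which $\nu$
has its lowest weight $-l(\nu)$, and $\|\gamma'v\|=q^{-l(\lambda)}$.

Let $C$ be the centralizer of $\nu$ in $G$. We claim that $v$ lies in
$k^\times C(k)v_-$. By the Bruhat decomposition, $v$ is a multiple of $u\,n\,v_-$,
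with $u\in U(k)$ and $n\in G(k)$ normalizing $T$. The weight of $nv_-$ occurs in
$v$, so $nv_-\in L_\nu$. As $2\rho$ is regular, this forces $n$ to fix $\nu$, that
is, $n\in C(k)$. Write $u=u_1u_2$, with $u_1\in C(k)$ and $u_2$ in the unipotent
radical of the parabolic subgroup $CU$. The element $u_2$ acts trivially on
$L_\nu$. So $v$ is a multiple of $cv_-$, with $c=u_1n\in C(k)$, as claimed.

Let $\nu'$ be such that $\gamma'c\in K_\infty t^{\nu'}U(F_\infty)$. Then
$q^{-l(\nu')}=\|\gamma'cv_-\|=q^{-l(\lambda)}$. Apply the last fact recalled in
\ref{satake} to $(\gamma'c)^{-1}$ and the uniformizer $t^{-1}$. It gives first
$\nu'\leq\lambda$, hence $\nu'=\lambda$, and then
$\gamma'c\in K_\infty t^\lambda$. By hypothesis $c$ commutes with $t^\lambda$. So
$\gamma'$ lies in $K_\infty t^\lambda\cap\Gamma'=\Gamma t^\lambda$, and the lemma
is proved.

We return to the proposition. For each simple root $\alpha$, choose
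$\lambda_\alpha\in\Lambda^+$ which is orthogonal to the other simple roots but
not to $\alpha$. Let $f$ be a common eigenfunction.

Suppose that $\mu\in\Lambda^+$ satisfies
$\langle\alpha,\mu\rangle>\langle\alpha,\lambda_\alpha\rangle$ for some $\alpha$.
The lemma then applies to $\lambda=\lambda_\alpha$ and $\nu=\mu-\lambda_\alpha$.
Let $\gamma_0\in G(k)$ and $\kappa\in K$. Since $\gamma_0$ normalizes $\Gamma$ and
$\Gamma'_\lambda$, we have
$$(T^\infty_\lambda f)(\gamma_0t^\nu\kappa)=f(\gamma_0t^\mu\kappa)+
\sum_{\gamma'\in\Gamma\backslash\Gamma'_\lambda,\ \gamma'\notin\Gamma t^\lambda}
f(\gamma_0\gamma't^\nu\kappa).$$
So the values of $f$ on $G_\mu$ are determined by its values on the sets
$G_{\mu'}$ with $l(\mu')<l(\mu)$.

By induction, $f$ is determined by its values on the $G_\mu$ such that
$\langle\alpha,\mu\rangle\leq\langle\alpha,\lambda_\alpha\rangle$ for all simple
$\alpha$. These $\mu$ are finite in number modulo the central coweights. For
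$\lambda$ central, $(T^\infty_\lambda f)(g)=f(t^\lambda g)$. Hence $f$ is
determined by finitely many of its values, which proves the proposition.

\section{Conclusions.}

We keep the notation of the introduction and of \ref{satake}.

\begin{theo}\label{main}
Let $G$ be a split connected reductive group and $F=k((t))$. Let $\sigma$ and $V$
be as above, and let $\chi:\cH\rightarrow E$ be a character. The following
conditions are equivalent:

(i) $|\xi(t^\lambda)\chi(\lambda)|\leq1$ for all $\lambda\in\Lambda^+$;

(ii) $\pi(\sigma,\chi)\otimes V$ has a non-zero $G(F)$-invariant seminorm;

(iii) there is a non-zero $G(F)$-equivariant map from $\pi(\sigma,\chi)\otimes V$
to an admissible unitary Banach representation.
\end{theo}

\subsection{Remarks.}

1) The character $\chi$ may vanish on part of $\Lambda^+$, so the supersingular
modules are included. No flatness of $X$ over $\cH$ is used.

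2) One cannot replace ``seminorm'' by ``norm'' in (ii). The representation
$\pi(\sigma,\chi)$ can be the principal series induced from the trivial
character, and then $\pi(\sigma,\chi)\otimes V$ contains $V$. If $G$ is semisimple
and $V$ is non-trivial, (i) holds but $V$ has no invariant norm.

\subsection{Proof of the theorem.}\label{proof}

It is clear that (iii) implies (ii), and (ii) implies (i) by
proposition~\ref{nec}. For the remaining implication we use:

\begin{lemma}\label{taylor}
Let $\cR$ be an affinoid $E$-algebra which is a domain, $\mathfrak{m}$ a maximal
ideal, and $I\subset\cR$ a non-zero subspace. There is a bounded linear form on
$\cR$ which is non-zero on $I$ and zero on $\mathfrak{m}I$.
\end{lemma}

\emph{Proof.} By Krull's intersection theorem, there is an $n\geq0$ with
$I\subset\mathfrak{m}^n$ and $I\not\subset\mathfrak{m}^{n+1}$. The ideal
$\mathfrak{m}^{n+1}$ is closed and has finite codimension. Any linear form on
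$\cR/\mathfrak{m}^{n+1}$ which is non-zero on the image of $I$ is suitable.

Suppose (i), so that the homomorphism $a$ of \ref{Y} takes its values in $\cO_E$.
Let $\cR$ be the completion of $E[\Lambda^+]$ for the norm
$\|\sum c_\nu x^\nu\|=\max|c_\nu|$. The monoid $\Lambda^+$ is finitely generated
and the norm is multiplicative, so $\cR$ is an affinoid domain. The character $a$
extends to $\cR$. Let $\mathfrak{m}$ be its kernel.

We place ourselves in the algebraic case of \ref{univ}. With $N$ as in
proposition~\ref{support}, put
$$\cE^*(y)=x^{2N\rho^\vee}\,\cE(j(y)),\qquad y\in Y.$$
The space $Y$ is spanned by the $gW$, and $j$ maps $W$ to the space of the
$\phi_w$ with $w\in\cW_{\mathrm{alg}}$. By proposition~\ref{support}, all the
exponents of $\cE^*(y)$ are therefore dominant. They satisfy $l(\nu)\geq0$, and
$\cE^*(y)$ lies in $\cN$, so they are finite in number. Thus
$\cE^*(y)\in E[\Lambda^+]\subset\cR$.

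By proposition~\ref{conv}, the map $\cE^*:Y\rightarrow\cR$ is $\Gamma$-invariant,
$E[\Lambda^+]$-linear and of norm at most $1$. It is non-zero, since
$\cW_{\mathrm{alg}}$ contains a function with $w(1)\neq0$.

Apply lemma~\ref{taylor} to the image of $\cE^*$, and let
$\varepsilon:Y\rightarrow E$ be the composite of $\cE^*$ with the resulting form.
Then $\varepsilon$ is non-zero, bounded and $\Gamma$-invariant, and
$\varepsilon(x^\lambda y)=a(\lambda)\varepsilon(y)$ for all $\lambda\in\Lambda^+$.
In particular it factors through $\pi(\sigma,\chi)\otimes V$.

For $y\in Y$, put $f_y(g)=\varepsilon(gy)$. This is a bounded function on
$\Gamma\backslash G(F)$, and the map $y\mapsto f_y$ is bounded and equivariant.
As the orbit maps of $Y$ are continuous, so is that of $f_y$. By
proposition~\ref{eigen},
$$(T^\infty_\lambda f_y)(g)=\varepsilon(s_\lambda\,gy)=a(s_\lambda)f_y(g).$$
So $y\mapsto f_y$ induces a non-zero equivariant map
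$\pi(\sigma,\chi)\otimes V\rightarrow\Pi(a)$. The target is admissible by
proposition~\ref{adm}, and the theorem is proved.

\subsection{}

For a smooth character $\delta:T(F)\rightarrow E^\times$, let $I(\delta)$ be the
space of locally constant functions $f:G(F)\rightarrow E$ such that
$f(uhg)=\delta(h)f(g)$ for $u\in U(F)$ and $h\in T(F)$. It is absolutely
irreducible if $\delta\circ\alpha^\vee\neq1$ for every simple root $\alpha$
(\cite{AHHV}).

\begin{cor}\label{ps}
Suppose that $I(\delta)$ is irreducible and that $m=1$. Then
$I(\delta)\otimes V$ has an invariant norm if and only if
$|\delta(t^\lambda)\xi(t^\lambda)|\leq1$ for all $\lambda\in\Lambda^+$. In that
case it has an invariant norm whose completion is admissible.
\end{cor}

\emph{Proof.} The restriction of $\delta$ to $T(\cO)$ factors through $T(k)$.
There is a $\sigma$ whose character $\psi$ is this restriction and which is
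regular, in the sense that the line $\sigma^{U^+(k)}$ has trivial stabilizer in
the Weyl group. Put $\chi(\lambda)=\delta(t^\lambda)$. For such a $\sigma$, the
map $\pi(\sigma,\chi)\rightarrow I(\delta)$ induced by $e$ is an isomorphism
(\cite{He2}; \cite{HV2} for arbitrary $F$). By the theorem and
proposition~\ref{adm}, it remains to check that $I(\delta)\otimes V$ is
irreducible.

Every open subgroup of $G(F)$ is Zariski dense, so its image spans
$\mathrm{End}(V)$. A non-zero subrepresentation of $I(\delta)\otimes V$ therefore
contains $f\otimes V$ for some $f\neq0$. The $f$ with this property form a
subrepresentation of $I(\delta)$, which proves the corollary.

\subsection{Locally analytic principal series.}

Suppose that $E$ is a valued extension of $F$, and let
$\delta:T(F)\rightarrow E^\times$ be a locally analytic character. Define
$I(\delta)^{\an}$ in the same way as $I(\delta)$, using locally analytic
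functions. Take $\omega=\delta|_{T(\cO)}$. Restriction to $K$ identifies
$I(\delta)^{\an}$ with $\cW^{\an}=\bigcup_s\cW_s$, and we give it the inductive
limit topology.

\begin{theo}\label{analytic}
If $|\delta(t^\lambda)|\leq1$ for all $\lambda\in\Lambda^+$, there is a non-zero
continuous equivariant map from $I(\delta)^{\an}$ to an admissible unitary Banach
representation. Conversely, these inequalities hold if $I(\delta)^{\an}$ has an
invariant norm.
\end{theo}

\emph{Proof.} The converse is Emerton's argument (\cite{Em}). Let
$f_0\in I(\delta)^{\an}$ be supported on $B(F)U^+(\cO)$ and equal to $1$ on
$U^+(\cO)$. The sum of the $ut^\lambda f_0$, for $u$ in
$U^+(\cO)/t^\lambda U^+(\cO)t^{-\lambda}$, is $\delta(t^\lambda)f_0$. An invariant
norm therefore forces $|\delta(t^\lambda)|\leq1$.

Suppose now that the inequalities hold, and put $a(\nu)=\delta(t^\nu)$ for all
$\nu\in\Lambda$. The locally analytic functions in $\cI$ form the
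subrepresentation $\cI^{\an}=\cW^{\an}\otimes E[\Lambda]$. Its quotient by the
relations $x^\nu=a(\nu)$ is $I(\delta)^{\an}$.

Let $\cR$ be the algebra of series $\sum_{\nu\in\Lambda}c_\nu x^\nu$ with
$|c_\nu a(\nu)|\rightarrow0$, normed by $\max|c_\nu a(\nu)|$. It is an affinoid
domain. Let $\mathfrak{m}$ be the kernel of $x^\nu\mapsto a(\nu)$.

Since $\mu+2d(\mu)\rho^\vee$ is dominant, we have
$|a(\mu)|\leq|a(2\rho^\vee)|^{-d(\mu)}$. Apply part 2) of
proposition~\ref{support} with $\epsilon=|a(2\rho^\vee)|/2$. For $w\in\cW_s$, the
coefficients of $\cE(g\phi_w)$ satisfy
$$|c_\mu a(\mu)|\leq C_s\,2^{-d(\mu)}\|w\|_s ,$$
with $C_s$ independent of $g$. An upper bound on $d(\mu)$ gives a lower bound on
$l(\mu)$, and so leaves only finitely many non-zero terms. Hence
$\cE(g\phi_w)$ lies in $\cR$, and its norm is at most $C_s\|w\|_s$.

We obtain an $E[\Lambda]$-linear map $\cE:\cI^{\an}\rightarrow\cR$. It is non-zero
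by proposition~\ref{conv}, applied to the restriction of $f_0$ to $K$.
Lemma~\ref{taylor} then gives a non-zero $\Gamma$-invariant linear form
$\varepsilon$ on $I(\delta)^{\an}$, and constants $C'_s$, such that
$|\varepsilon(gw)|\leq C'_s\|w\|_s$ for all $g\in G(F)$ and $w\in\cW_s$.

The group $K$ acts continuously on $\cW_s$. So, as in \ref{proof}, sending $w$ to
the function $g\mapsto\varepsilon(gw)$ defines a non-zero continuous equivariant
map $I(\delta)^{\an}\rightarrow\Pi(a|_{\Lambda^+})$. Proposition~\ref{adm}
completes the proof.

\end{document}
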